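# Sharp front propagation without a maximum principle: marginal stability for Swift–Hohenberg and higher order Fisher-KPP equations

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the large time behaviour of invasion fronts for a class of one-dimensional parabolic equations of any even order. The class contains the Swift–Hohenberg and extended Fisher-KPP equations. No parameter is assumed small, and the initial datum need not be close to a front.

We construct the critical front and prove its uniqueness. When the equation forms patterns, this front is time periodic in its own frame. It attracts the solutions issued from an open and dense set of steep data, and from small localised data satisfying an explicit condition. Its position and phase are found up to $O(t^{-3/5})$. They contain Bramson's logarithmic delay and the $t^{-1/2}$ correction predicted by Ebert and van Saarloos.

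## 1. Introduction

### 1.1 Model and question

We study the invasion of the unstable state $u=0$ in

$$u_t=P(\partial_x)u-g(u),\qquad t>0,\ x\in\mathbb R.\tag{1.1}$$

Here $P$ is a real polynomial of degree $2m$ whose leading coefficient has the sign of $(-1)^{m+1}$. The function $g$ is $C^1$, with

$$g(0)=0,\qquad 0\le g'(u)\le C(|u|+u^2),\qquad \lim_{|u|\to\infty}g(u)/u=+\infty.\tag{1.2}$$

The usual choices are $u^3$ and $|u|u$. The sign of $g'$ is the Fisher-KPP condition. It is imposed on the whole line because solutions change sign when $m\ge2$. The main example is

$$u_t=-u_{xxxx}+\beta u_{xx}+\mu u-g(u).\tag{1.3}$$

For $\beta,\mu>0$ this is the extended Fisher-KPP equation. For $\beta=-2$, $\mu=\varepsilon-1$ and $g(u)=u^3$ it is the Swift–Hohenberg equation.

In the frame $y=x-c_*t$, the linearised equation has the solutions $e^{(ik-\lambda_*)y+\ell(k)t}$, where

$$\ell(k)=P(ik-\lambda_*)+c_*(ik-\lambda_*).$$

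We assume that one of these waves is marginally stable.

**(H)** *There are $c_*,\lambda_*>0$, $k_*\ge0$, $\omega_*\in\mathbb R$ and $D\in\mathbb C$ with $\operatorname{Re}D>0$, such that*

$$\ell(k)=i\omega_*-D(k-k_*)^2+O(|k-k_*|^3)\ \text{ near }k_*,\qquad \operatorname{Re}\ell(k)<0\ \text{ for real }k\neq\pm k_*.$$

*If $k_*>0$, then $\omega_*\ne0$.*

The number $c_*$ is the linear spreading speed. If $k_*=0$, then $\omega_*=0$ and $D$ is real, and we set $\mathbb K=\mathbb R$. Otherwise we set $\mathbb K=\mathbb C$. We write $\Theta=k_*y+\omega_*t$.

Let us check (H) for (1.3). The function

$$\Omega(\lambda)=\max_k\operatorname{Re}P(ik-\lambda)=\mu+\beta\lambda^2-\lambda^4+(3\lambda^2-\beta/2)_+^2$$

is $C^1$, convex and increasing on $\mathbb R_+$. Instability of $0$ means $\Omega(0)>0$. Let $c_*$ be the minimum of $\Omega(\lambda)/\lambda$, attained at $\lambda_*$. Then $c_*=\Omega'(\lambda_*)$, so that $\ell'$ vanishes where $\operatorname{Re}\ell$ is maximal. We exclude the curve $\beta=\sqrt{12\mu}$, and two cases remain.

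- If $\mu>0$ and $\beta>\sqrt{12\mu}$, then $k_*=0$ and $D=\beta-6\lambda_*^2>0$.
- Otherwise $k_*^2=3\lambda_*^2-\beta/2>0$ and $\operatorname{Re}\ell(k)=-(k^2-k_*^2)^2$. In this case
$$c_*=8\lambda_*(\lambda_*^2+k_*^2),\qquad \omega_*=8\lambda_*k_*^3,\qquad D=4k_*^2+12i\lambda_*k_*.$$

In particular (H) holds for the Swift–Hohenberg equation for every $\varepsilon>0$, with $12\lambda_*^2=\sqrt{1+6\varepsilon}-1$.

The marginal stability conjecture predicts that a localised perturbation of $0$ spreads at the speed $c_*$, selects a definite front, and leaves behind a pattern of wave number $\omega_*/c_*$. The question is whether this is true, and whether Bramson's expansion of the front position survives the loss of the maximum principle.

### 1.2 Main results

The first result identifies the front.

**Theorem 1.1.** *For each $a\in\mathbb K$, equation (1.1), written in the frame $y=x-c_*t$, has exactly one bounded solution $U_a(t,y)$, defined for all $t\in\mathbb R$, such that*

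$$e^{\lambda_*y}U_a(t,y)-\operatorname{Re}(a\,y\,e^{i\Theta})\quad\text{is bounded for }t\in\mathbb R,\ y\ge0.$$

*We have $U_0=0$ and*

$$U_a(t+\tau,y-s)=U_{a\exp(i\omega_*\tau+(\lambda_*-ik_*)s)}(t,y).\tag{1.4}$$

If $k_*=0$, the $U_a$ with $a\ne0$ are translates of two travelling waves $U_{\pm1}$. If $k_*>0$, they are space-time translates of the single front $U_1$, which has the period $2\pi/|\omega_*|$ in $t$.

The initial data belong to the space $\mathcal X$ with norm

$$\|u_0\|_{\mathcal X}=\big\|\big(1+(1+x_+)^4e^{\lambda_*x}\big)u_0\big\|_\infty .$$

It contains all bounded functions that vanish for large positive $x$.

**Theorem 1.2.** *For every $u_0\in\mathcal X$ there is $\alpha=\alpha(u_0)\in\mathbb K$ with the following property. Set*

$$a(t)=\frac{\alpha}{t^{3/2}}\Big(1-\frac{3\sqrt\pi}{\lambda_*\sqrt{Dt}}\Big).$$

*Then, for large $t$ and all $y\in\mathbb R$,*

$$|u(t,c_*t+y)-U_{a(t)}(t,y)|\le Ct^{-21/10}(1+y_+)^3e^{-\lambda_*y}.\tag{1.5}$$

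Suppose that $\alpha\ne0$, and set

$$X(t)=c_*t-\frac{3}{2\lambda_*}\ln t+\frac{\ln|\alpha|}{\lambda_*}-\frac{3\sqrt\pi}{\lambda_*^2\sqrt t}\operatorname{Re}\frac1{\sqrt D}.$$

By (1.4) and (1.5) we have, uniformly for $y$ in any right half-line,

$$u(t,X(t)+y)=\begin{cases}U_{\operatorname{sgn}\alpha}(y)+O(t^{-3/5})&\text{if }k_*=0,\\ U_1(t+\tau(t),y)+O(t^{-3/5})&\text{if }k_*>0,\end{cases}$$

where

$$\omega_*\tau(t)=\arg\alpha+k_*(X(t)-c_*t)-\frac{3\sqrt\pi}{\lambda_*\sqrt t}\operatorname{Im}\frac1{\sqrt D}.$$

The condition $\alpha\ne0$ is the typical one.

**Theorem 1.3.**

1. *The map $\alpha$ is continuous on $\mathcal X$, and $\{\alpha\ne0\}$ is open and dense. Every datum can be moved into this set by an arbitrarily small, compactly supported perturbation.*
2. *Let $\varphi$ be bounded and compactly supported, with $\widehat\varphi:=\int e^{(\lambda_*-ik_*)x}\varphi(x)\,dx\neq0$. Set $\iota=1$ if $k_*=0$ and $\iota=2$ otherwise. Then, as $\delta\to0^+$,*
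$$\alpha(\delta\varphi)\sim\frac{\iota\,\widehat\varphi}{2\sqrt\pi\,\lambda_*D^{3/2}}\ \delta\ln\frac1\delta .$$

Some such restriction is unavoidable. If $g$ is odd, so is $\alpha$. By the Borsuk–Ulam theorem, $\alpha$ then vanishes somewhere on each sphere centred at $0$ in a three-dimensional space of data. For these data, (1.5) shows that the solution lags behind Bramson's position. We prove no lower bound on their speed.

The last result identifies the pattern left by the front.

**Theorem 1.4.** *Consider (1.3) with $g(u)=u^3$ and $k_*>0$. If $t_n\to+\infty$, a subsequence of $U_1(t_n,x-c_*t_n)$ converges locally uniformly to a steady state $u_\infty\not\equiv0$ satisfying*

$$u_\infty(x+\pi c_*/\omega_*)=-u_\infty(x).$$

### Organisation of the paper

Everything rests on the function $z=e^{\lambda_*y}u$. Because $u$ is bounded, $z$ is negligible to the left of a layer of logarithmic width. To the right of that layer the nonlinearity is negligible. Inside it we only know that the nonlinearity dissipates the $L^2$ norm. Hardy's inequality turns these three facts into a Dirichlet condition for the amplitude of $z$. They also hold for the difference of two solutions, and this replaces the comparison principle.

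Section 2 gives the energy estimates and Section 3 the Dirichlet approximation. Section 4 iterates it, first towards small scales and then towards large times. Sections 5 to 8 prove the four theorems in order. References are gathered in Section 9.

## 2. The Cauchy problem and its energy inequality

From now on we write $\lambda$ for $\lambda_*$. The notation $R^{-\infty}$ denotes a quantity that is $O(R^{-j})$ for every $j$. The scale $R$ is always assumed large.

### 2.1 Boundedness

**Lemma 2.1.** *For $u_0\in L^\infty$ the solution of (1.1) is global, and $\sup|u|$ is bounded in terms of $\|u_0\|_\infty$.*

*Proof.* Let $h=1/\cosh(x-x_0)$. Gårding's inequality and (1.2) give

$$\frac d{dt}\int h^2u^2\le-\int h^2u^2+C.$$

So the $L^2$ norms of $u$ on unit intervals stay bounded. For $t\le1$, the kernel of $e^{tP(\partial_x)}$ is bounded by $Ct^{-1/2m}\exp(-|x|t^{-1/2m})$. Moreover $|g(u)|\lesssim(1+\|u\|_\infty)u^2$. Duhamel's formula then yields

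$$\|u(t)\|_\infty\le C_\tau+C\tau^{1-1/2m}\sup_{[t-\tau,t]}\|u\|_\infty .$$

It suffices to fix $\tau$ small. ∎

### 2.2 Weights and amplitudes

In the moving frame, $z=e^{\lambda y}u$ solves

$$z_t=Lz-e^{\lambda y}g(e^{-\lambda y}z),\tag{2.1}$$

where $L$ has the symbol $\ell$. Let $u_1$ be a bounded solution and $u_2$ a bounded exact or approximate solution, possibly $0$. Then $w=z_1-z_2$ satisfies

$$w_t=Lw-Vw+r,\qquad 0\le V\lesssim|u_1|+|u_2|,\tag{2.2}$$

where $-r$ is the residual of $z_2$ in (2.1).

Fix a smooth nondecreasing $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi(y)=y$ on $[2,\infty)$. Set

$$\|w\|_{p,R}=\|\chi(y/R)^pw\|_{L^2},\qquad p\in\{-2,3\}.$$

We omit the indices when they are clear. With $h=\chi(y/R)^p$ or $h=1$, the kernel bound above gives, uniformly in $R\ge1$,

$$\|hw(t+1)\|_\infty\lesssim\|hw(t)\|_{L^2}+\sup_{[t,t+1]}\|hr\|_\infty .\tag{2.3}$$

If $r=0$, it also shows that $\|hw\|_\infty$ grows by at most a fixed factor in a unit of time.

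The *amplitude* of a real function $w$ is

$$B_w=w\ \text{ if }k_*=0,\qquad B_w=e^{-ik_*y}(w-iw_y/k_*)\ \text{ if }k_*>0.$$

In both cases $w=\operatorname{Re}(B_we^{ik_*y})$. In the second case $|B_w'|=|w_{yy}+k_*^2w|/k_*$. For any $\mathbb K$-valued $B$ and any unit interval $I$,

$$\|B\|_{L^2(I)}\lesssim\|\operatorname{Re}(Be^{ik_*y})\|_{L^2(I)}+\|B'\|_{L^2(I)}.\tag{2.4}$$

This is clear for constant $B$, and follows in general from Poincaré's inequality.

### 2.3 The energy inequality

**Lemma 2.2.** *There is $\theta>0$ such that, if $h>0$ satisfies $|h^{(j)}|\le C_jR^{-j}h$ for all $j$, then*

$$\int h^2\,w\,Lw\le-\theta\|hB_w'\|_{L^2}^2+CR^{-2}\|hw\|_{L^2}^2 .$$

*Proof.* Set $W=hw$ and

$$q(k)=\operatorname{dist}(k,\{\pm k_*\})(1+|k|)^{m-1},\qquad \mathcal D=\|q\widehat W\|_{L^2}^2 .$$

By (H) we have $\operatorname{Re}\ell\lesssim-q^2$ and $|\ell'|\lesssim q\,(1+|k|)^{m-1}$. Also $\|W\|_{H^m}^2\lesssim\mathcal D+\|W\|_{L^2}^2$.

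Leibniz' rule gives $hL(h^{-1}W)=LW+\sum_{j\ge1}h_jL_jW$. Here $L_j$ has a symbol proportional to $\ell^{(j)}$, and $h_j$ is $O(R^{-j})$ together with its derivatives.

We use the duality between $H^{1-m}$ and $H^{m-1}$. The term $j=1$ contributes at most $CR^{-1}\mathcal D^{1/2}\|W\|_{H^{m-1}}$ to the integral. The terms $j\ge2$ contribute at most $CR^{-2}\|W\|^2_{H^{m-1}}$. Hence the integral is at most $-\theta'\mathcal D+CR^{-2}\|W\|_{L^2}^2$ for some $\theta'>0$.

Finally $\|hB_w'\|_{L^2}\lesssim\mathcal D^{1/2}+R^{-1}\|W\|_{H^1}$, because $m\ge2$ when $k_*>0$. ∎

Since $\operatorname{Re}\ell\le0$ and $V\ge0$, the norm $\|z(t)\|_{L^2}$ is nonincreasing. By (2.3), a solution with $u_0\in\mathcal X$ therefore satisfies, for all $t\ge0$,

$$|u(t,c_*t+y)|\lesssim\min(1,e^{-\lambda y}).\tag{2.5}$$

We say that (2.2) satisfies **(S$_R$)** on a time interval $J=[t_0,t_1]$ if $t_1-t_0\le8R^2$ and, for some constant $C_0$,

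$$0\le V\le\min(C_0,R^{C_0}e^{-\lambda y/2}),\qquad |w|\le C_0e^{\lambda y}\ \text{ for }y\le0 .$$

All constants may depend on $C_0$. We set

$$\Lambda=\ln^2R,\qquad \xi_R(y)=1+\min(y_+,R),\qquad F=R\Lambda\sup_J\|\xi_Rr\|_{p,R}+R^{-\infty}.$$

Under (S$_R$), $V=R^{-\infty}$ for $y\ge\Lambda$, and $\|w\|_{L^2(-\infty,-\Lambda)}=R^{-\infty}$.

**Lemma 2.3.** *Under (S$_R$),*

$$\|B_w/\xi_R\|_{L^2(-\infty,R)}\lesssim\Lambda\|B_w'\|+R^{-\infty},\tag{2.6}$$

$$\sup_J\|w\|^2+\int_J\|B_w'\|^2dt\lesssim\|w(t_0)\|^2+F^2 .\tag{2.7}$$

*The decay of $V$ for $y>0$ is not needed here.*

*Proof.* The weight equals $1$ on $(-\infty,R)$. By (2.4), $\|B_w\|_{L^2(-\infty,-\Lambda)}\lesssim\|B_w'\|+R^{-\infty}$, and the same bound follows for $|B_w(-\Lambda)|$. Hardy's inequality on $(-\Lambda,R)$ then gives this bound for $B_w/(1+y+\Lambda)$. Since $1+y+\Lambda\le(1+\Lambda)\xi_R$ there, (2.6) follows.

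Consequently, with $h=\chi(y/R)^p$,

$$\Big|\int h^2rw\Big|\lesssim\|\xi_Rr\|\,\big(\Lambda\|B_w'\|+R^{-1}\|w\|+R^{-\infty}\big).$$

Lemma 2.2 and the sign of $V$ yield

$$\frac d{dt}\|w\|^2+\theta\|B_w'\|^2\lesssim R^{-2}(\|w\|^2+F^2).$$

Gronwall's lemma gives (2.7). ∎

## 3. An effective Dirichlet condition

An *envelope* is an odd $\mathbb K$-valued function $A(y)$. Its norms are taken over $y>0$. We set

$$\sigma=R^{7/8},\qquad |||A|||=\sum_{j=0}^{2m}\sigma^j\|\partial^jA\|_{p,R},\qquad \mathcal E_tA=\mathbf 1_{y>0}\operatorname{Re}(Ae^{i\Theta}).$$

Let $S(t)$ be the convolution with $G(t,y)=(4\pi Dt)^{-1/2}e^{-y^2/4Dt}$. On envelopes it solves $A_t=DA_{yy}$ with a Dirichlet condition at $y=0$. For $t\le8R^2$ it is uniformly bounded for $\|\cdot\|$ and $|||\cdot|||$.

**Proposition 3.1.** *Assume (S$_R$) on $J=[t_0,t_1]$.*

1. *For every envelope $A_0$ and every $t\in J$,*
$$\|w(t)-\mathcal E_tS(t-t_0)A_0\|\lesssim\|w(t_0)-\mathcal E_{t_0}A_0\|+R^{-1/10}|||A_0|||+F .$$
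2. *Every subinterval of $J$ of length at least $R^2/4$ contains a time $t'$ for which some envelope $A$ satisfies*
$$|||A|||+R^{1/10}\|w(t')-\mathcal E_{t'}A\|\lesssim\|w(t_0)\|+F .$$

*Proof.* Fix a smooth $\zeta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

*Part 1.* Set $N=|||A_0|||$, $A=S(t-t_0)A_0$ and $w^{\rm app}=\zeta(y/\Lambda)\mathcal E_tA$. By (H), there are constants $d_j\in\mathbb K$ such that

$$e^{-i\Theta}(\partial_t-L)(Ae^{i\Theta})=A_t-DA_{yy}-\sum_{j=3}^{2m}d_j\partial^jA .\tag{3.1}$$

On $[0,2\Lambda]$, Sobolev's inequality gives $|A'|\lesssim\sigma^{-3/2}N$. Since $A$ is odd, $|A|\lesssim\Lambda\sigma^{-3/2}N$ there. Hence

$$\|w^{\rm app}-\mathcal E_tA\|\lesssim\Lambda^{3/2}\sigma^{-3/2}N .$$

Write $(\partial_t-L+V)w^{\rm app}=r_1+r_2$, where $r_2$ collects the derivatives of the cut-off and is supported in $[\Lambda,2\Lambda]$. Then

$$\|r_1\|\lesssim\sigma^{-3}N,\qquad \|r_2\|\lesssim\Lambda^{3/2}\sigma^{-3/2}N .$$

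It follows that

$$R\Lambda\|\xi_R(r_1+r_2)\|\lesssim\big(\Lambda R^{-5/8}+\Lambda^{7/2}R^{-5/16}\big)N\lesssim R^{-1/10}N .$$

The function $w-w^{\rm app}$ satisfies (S$_R$) with the source $r-r_1-r_2$. Apply (2.7) to it.

*Part 2.* By (2.7), the subinterval contains a time $t'$ at which $B=e^{-i\omega_*t'}B_w$ satisfies

$$\|B'\|\lesssim R^{-1}(\|w(t_0)\|+F).$$

By (2.4), $\|B\|\lesssim\|w(t_0)\|+F$. By (2.6),

$$\|B\|_{L^2(-\infty,2\sigma)}\lesssim\sigma\Lambda\|B'\|+R^{-\infty}.$$

Let $\widetilde B$ be the odd extension of $\zeta(y/\sigma)B$. Then $\|\widetilde B'\|\lesssim\Lambda\|B'\|+R^{-\infty}$. Let $A$ be the convolution of $\widetilde B$ with an even mollifier of width $\sigma$. We have $|||A|||\lesssim\|B\|$ and $\|A-\widetilde B\|\lesssim\sigma\|\widetilde B'\|$. Therefore

$$\|w(t')-\mathcal E_{t'}A\|\lesssim\sigma\Lambda\|B'\|+R^{-\infty}.$$

It remains to note that $\sigma\Lambda/R\lesssim R^{-1/10}$. ∎

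## 4. From one scale to the next

### 4.1 Carrying an estimate back to the front

The mean slope of $w$ at the scale $\rho$ is measured by

$$K(t,\rho)=\rho^{-3/2}\|w(t)\|_{-2,\rho}.$$

It hardly increases when the scale decreases.

**Proposition 4.1.** *Assume (S$_R$) on $J=[t-R^2,t]$, and set*

$$\mathcal F=\sup_{t'\in J,\ 1\le\rho\le R}\rho^{-1/2}\|\xi_\rho r(t')\|_{-2,\rho}.$$

*For every $\epsilon>0$ and every $\rho\in[1,R]$,*

$$K(t,\rho)\le C_\epsilon R^\epsilon\big(K(t-R^2,R)+\mathcal F\big)+R^{-\infty}.$$

*Proof.* Set $\eta=\min(\epsilon,1)/20$ and $N=\|w(t-R^2)\|_{-2,R}+F$. Apply Part 2 of Proposition 3.1 in the first quarter of $J$, and then Part 1. For $t'\in[t-R^2/2,t]$ we obtain

$$\|w(t')-\mathcal E_{t'}A(t')\|_{-2,R}\lesssim R^{-1/10}N .$$

Here $A(t')$ is an envelope of norm $O(N)$ that has evolved under $S$ for a time at least $R^2/4$. Being odd, it satisfies $|A(t',y)|\lesssim R^{-3/2}Ny$ on $[0,R]$.

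For $y\ge R$ and $\rho\le R$ we have $\chi(y/\rho)^{-2}\lesssim(\rho/R)^2\chi(y/R)^{-2}$. Thus $\|A(t')\|_{-2,\rho}\lesssim(\rho/R)^{3/2}N$.

If $R^{1-\eta}\le\rho\le R$, then $R^{-1/10}\le(\rho/R)^{3/2}$. Hence

$$K(t',\rho)\lesssim R^{-3/2}N\lesssim K(t-R^2,R)+\Lambda\mathcal F+R^{-\infty}.$$

Use this with $\rho=R_1:=R^{1-\eta}$ and $t'=t-R_1^2$. Then repeat the argument with $R_1$ in place of $R$, and continue until the scale falls below $R^\eta$. The number of steps depends only on $\eta$. At each step (S) holds with $C_0/\eta$ in place of $C_0$. This settles the range $\rho\ge R^\eta$.

For smaller $\rho$, use $\|w\|_{-2,\rho}\le\|w\|_{-2,R^\eta}$, which costs a factor $R^{3\eta/2}$. ∎

### 4.2 The diffusive zone

In this subsection $p=3$. Set

$$\Gamma(t,y)=\frac y{t^{3/2}}e^{-y^2/4Dt},\qquad M(A)=\frac1{2\sqrt\pi D^{3/2}}\int_0^\infty yA(y)\,dy .$$

We have $|M(A)|\lesssim R^{3/2}\|A\|_{3,R}$ and $\|\Gamma(t)\|_{3,\sqrt t}=Ct^{-3/4}$. For $t\gtrsim R^2$,

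$$\|S(t)A-M(A)\Gamma(t)\|_{3,\sqrt t}\lesssim(R/\sqrt t)^3\|A\|_{3,R}.\tag{4.1}$$

To see this, split $A$ at $|y'|=\sqrt t$. For the outer part, each of the two terms on the left satisfies the bound separately. For the inner part, the function

$$G(t,y-y')-G(t,y+y')+2y'G_y(t,y)$$

has norm $O(y'^3t^{-7/4})$, while $\int_0^{\sqrt t}y'^3|A|\,dy'\lesssim t^{1/4}R^3\|A\|_{3,R}$.

**Proposition 4.2.** *Let $w$ solve (2.2) for $t\ge t_*$, with $\|w(t_*)\|_{3,1}<\infty$. Assume that*

$$V\le C_0\min(1,e^{-\lambda y}),\qquad |w|\le C_0e^{\lambda y}\ \text{ for }y\le0,$$

*and that $\|\xi_{\sqrt t}\,r(t)\|_{3,\sqrt t}\lesssim t^{-25/12}\ln t$ for large $t$.*

1. *There is $\alpha[w]\in\mathbb K$ such that*
$$\|w(t)-\mathcal E_t(\alpha[w]\Gamma(t))\|_{3,\sqrt t}=o(t^{-3/4}).$$
2. *If $\alpha[w]=0$, then $\|w(t)\|_{3,\sqrt t}\lesssim t^{-3/4-7/10}$.*
3. *Let $r=0$ and $t_*\le t_0\le2R^2$. For an envelope $A_0$, set*
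$$N_0=R^{3/2}\big(|||A_0|||+R^{1/10}\|w(t_0)-\mathcal E_{t_0}A_0\|\big).$$
*Then $|\alpha[w]-M(A_0)|\lesssim R^{-1/10}N_0+R^{-\infty}$.*

By (2.4), the number $\alpha[w]$ is uniquely determined by Part 1. It is therefore additive in $w$.

*Proof.* For Parts 1 and 2 take $R$ large, $t_0=R^2$ and $A_0=0$. In all cases set $R_n=2^nR$. Part 2 of Proposition 3.1 provides successive times $t_n\in[R_n^2,2R_n^2]$ and envelopes $A_n$, for $n\ge1$.

With norms at the scale $R_n$, define $N_n$ in the same way as $N_0$. Set

$$E_0=A_0,\qquad E_{n+1}=A_{n+1}-S(t_{n+1}-t_n)A_n,$$

$$e_n=R_n^{3/2}\|E_n\|,\qquad \nu_n=R_n^{3/2}\|A_n\|.$$

Let $f_n=R_n^{3/2}F$, where $F$ refers to the step from $t_n$ to $t_{n+1}$. Then $f_n\lesssim R_n^{-8/5}$, and $f_n=R_n^{-\infty}$ if $r=0$.

Since $R_n^{3/2}\|w(t_n)\|\le\nu_n+R_n^{-1/10}N_n$, the choice of $A_{n+1}$ gives

$$N_{n+1}\lesssim\nu_n+R_n^{-1/10}N_n+f_n .\tag{4.2}$$

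Part 1 of Proposition 3.1 then bounds $\mathcal E_{t_{n+1}}E_{n+1}$. Also $\|E_{n+1}'\|\lesssim R_n^{-7/8}(|||A_n|||+|||A_{n+1}|||)$. By (2.4),

$$e_{n+1}\lesssim R_n^{-1/10}N_n+f_n .\tag{4.3}$$

Now $A_n=\sum_{j\le n}S(t_n-t_j)E_j$, with $t_j\le t_n/2$ for $j<n$. So (4.1) gives $\nu_n\lesssim\sum_{j\le n}e_j$. Therefore

$$N_{n+1}\lesssim N_0+\sum_{j\le n}\big(R_j^{-1/10}N_j+f_j\big).$$

The discrete Gronwall lemma yields $\sup_nN_n\lesssim N_0+\sum_jf_j$. Hence the series $\alpha[w]=\sum_{j\ge0}M(E_j)$ converges, and Part 3 follows from (4.3).

Using (4.1) again,

$$R_n^{3/2}\|A_n-\alpha[w]\Gamma(t_n)\|\lesssim\sum_{j\ge0}\min\big(1,(R_j/R_n)^{3/2}\big)e_j .\tag{4.4}$$

The right side tends to $0$. This proves Part 1 at the times $t_n$, and Proposition 3.1 extends it to the intermediate times.

Suppose finally that $\alpha[w]=0$. If $N_n=O(R_n^{-\gamma})$, then (4.3), (4.4) and (4.2) give the same bound with the exponent $\min(\gamma+1/10,\,7/5)$. Starting from $\gamma=0$, we reach $\gamma=7/5$ in finitely many steps. Part 2 follows from (2.7). ∎

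## 5. The critical front

This section proves Theorem 1.1. Let $Z_a(t)=\mathcal E_t(ay)$. Call a bounded entire solution $U$ *admissible for $a$* if, for large $R$,

$$\sup_t\|e^{\lambda y}U(t)-Z_a(t)\|_{-2,R}\lesssim R^{3/2-1/20}.\tag{5.1}$$

A solution with the property stated in Theorem 1.1 is admissible.

### Uniqueness

By (2.3), an admissible solution satisfies $|e^{\lambda y}U|\lesssim\chi(y)^2$. So the difference $w$ associated with two of them satisfies (S$_R$) for all large $R$, with $r=0$. Moreover $K(t-R^2,R)\lesssim R^{-1/20}$. Apply Proposition 4.1 with $\epsilon=1/40$ and let $R\to\infty$. We obtain $w=0$.

### Existence

Let $z^{t_1}$ solve (2.1) with $z^{t_1}(t_1)=Z_a(t_1)$. By Lemma 2.1, $e^{-\lambda y}z^{t_1}$ is bounded independently of $t_1$. By (2.7) and (2.3), $|z^{t_1}|\lesssim R^{3/2}\chi(y)^2$ on $[t_1,t_1+4R^2]$. Hence (S$_R$) holds for these functions and for their differences.

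The envelope $ay$ is invariant under $S$, and $|||ay|||\lesssim R^{3/2}$ for $p=-2$. Proposition 3.1 gives

$$\|z^{t_1}(t)-Z_a(t)\|_{-2,R}\lesssim R^{3/2-1/10},\qquad 0\le t-t_1\le4R^2 .\tag{5.2}$$

Let $t-t_1=R^2$ and $R^2\le t-t_2\le4R^2$. At the time $t_1$, the difference $z^{t_2}-z^{t_1}$ is bounded by (5.2). Proposition 4.1 yields

$$\|z^{t_2}(t)-z^{t_1}(t)\|_{-2,\rho}\lesssim R^{-1/20}\rho^{3/2},\qquad 1\le\rho\le R.$$

These bounds are summable over dyadic $R$. Thus $e^{-\lambda y}z^{t_1}$ converges as $t_1\to-\infty$. By parabolic estimates, the limit $U_a$ is a bounded entire solution. The same summation, together with (5.2), gives (5.1).

Translates of admissible solutions are admissible, for the value of $a$ indicated in (1.4). Uniqueness therefore gives (1.4), and also $U_0=0$.

### Behaviour at infinity

Let $|a|=1$ and $\Phi=e^{\lambda y}U_a$. We claim that, for some $b\in\mathbb K$ and $\kappa>0$,

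$$\Phi(t,y)=\operatorname{Re}\big(a(y+b)e^{i\Theta}\big)+O(e^{-\kappa y}),\qquad y\ge1 .\tag{5.3}$$

The same bound holds for the derivatives of the remainder that occur in (2.1).

Indeed $\Phi_t-L\Phi=\Sigma$, where $\Sigma=-e^{\lambda y}g(U_a)=O(e^{-\lambda|y|/2})$. Assume $k_*>0$ and expand in Fourier series in $t$:

$$(ij\omega_*-L)\Phi_j=\Sigma_j,\qquad j\in\mathbb Z.$$

For $j\ne\pm1$, (H) shows that $|ij\omega_*-\ell(k)|$ is bounded below on a strip $|\operatorname{Im}k|\le\kappa$, uniformly in $j$. Each $\Phi_j$ is tempered, so

$$\sum_{j\ne\pm1}\|e^{\kappa y}\Phi_j\|_{L^2}^2<\infty .$$

For $j=1$ we have a linear ODE whose only imaginary characteristic root is the double root $ik_*$. Its polynomially bounded solution is $e^{ik_*y}$ times an affine function, up to an exponentially small term as $y\to+\infty$. The slope is fixed by (5.1). The case $j=-1$ is the conjugate one. If $k_*=0$, then $\Phi$ is stationary and only the ODE argument is needed.

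Interior parabolic estimates give the pointwise bounds in (5.3). By (1.4), this covers every $a$ and completes the proof of Theorem 1.1. ∎

## 6. Large time convergence

This section proves Theorem 1.2. By (2.5), Proposition 4.2 applies to $z$, with $r=0$. We define $\alpha(u_0)=\alpha[z]$. The proof consists in comparing $z$ with an accurate approximate solution $z^{\rm app}$. If $\alpha=0$, we take $z^{\rm app}=0$ and go directly to Section 6.2.

### 6.1 The approximate solution

Let $\alpha\ne0$ and $s(t)=\lambda^{-1}\ln|a(t)|$. Near the front we use

$$\Phi(t,y)=e^{\lambda y}U_{a(t)}(t,y).$$

By (1.4), $U_{a(t)}$ is a fixed front, translated in space and time by amounts whose derivatives are $O(1/t)$. By (5.3), for $y\ge0$, the function $\Phi$ equals $\mathcal E_tI$ up to $O(e^{-\kappa y})$, where

$$I(t,y)=a(t)\big(y+b-s(t)\big).$$

The value $I(t,0)$ contains a term $t^{-3/2}\ln t$. We need a solution of the heat equation that matches it. Set

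$$\Psi(\eta)=-2e^{-\eta^2/4}\int_0^\infty\frac{1-e^{-\eta v/2}}{v}\,e^{-v^2/4}\,dv .$$

Then $\Psi'+\eta\Psi/2=-\int_0^\infty e^{-(v+\eta)^2/4}dv$. Hence

$$\Psi''+\tfrac\eta2\Psi'+\tfrac12\Psi=e^{-\eta^2/4},\qquad \Psi(0)=0,\qquad \Psi'(0)=-\sqrt\pi .$$

With $\eta=y/\sqrt{Dt}$, the function

$$H(t,y)=-2\,\partial_t\Big[t^{-1/2}\big(e^{-\eta^2/4}\ln t+\Psi(\eta)\big)\Big]$$

solves $H_t=DH_{yy}$. Since $|\arg\eta|<\pi/4$, it has Gaussian decay for $y>0$, as do its derivatives. Moreover

$$H(t,0)=t^{-3/2}(\ln t-2),\qquad H_y(t,0)=-2\sqrt\pi\,D^{-1/2}t^{-2}.$$

For $y\ge0$, set

$$A=\alpha\Big(\Gamma+d_3t\,\Gamma_{yyy}+\frac3{2\lambda}H+d_0\Gamma_y\Big),$$

with $d_3$ as in (3.1), or $d_3=0$ if $m=1$. At $y=0$, both $t\Gamma_{yyy}$ and $\Gamma_y$ are multiples of $t^{-3/2}$, and both have zero slope. We can therefore choose $d_0\in\mathbb K$ so that

$$A(t,0)=\alpha t^{-3/2}\big(b-\lambda^{-1}\ln(|\alpha|t^{-3/2})\big),\qquad A_y(t,0)=a(t).$$

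The second identity is the origin of the $t^{-1/2}$ correction.

For $y\ge0$ we have

$$|A_{yy}|+|A_t|+|I_t|\lesssim t^{-5/2}(y+\ln t),\qquad |\partial_y^jA|\lesssim t^{-5/2}\quad(j\ge3).$$

Also $A-I=O(t^{-2}\ln t)$ at $y=0$, where its slope vanishes. Consequently

$$|A-I|\lesssim t^{-2}\ln t+t^{-5/2}y^3 .\tag{6.1}$$

With $Y=t^{1/6}$, we define

$$z^{\rm app}=\Phi+\zeta(y/Y)\,\mathcal E_t(A-I).$$

Let us estimate its residual in (2.1). For $y\ge Y$, all nonlinear terms are $O(e^{-\lambda y/2})$. The other terms are treated in two zones.

- **The zone $y\le2Y$.** The motion of the front contributes $O(t^{-5/2}(1+(y-s)_+))$, and also $O(e^{\lambda y})$. On $[Y,2Y]$ we have $A-I=O(t^{-2}\ln t)$ and $(A-I)_y=O(t^{-13/6})$. The higher derivatives and the time derivative of $A-I$ are $O(t^{-7/3})$. By (3.1), the cut-off term contributes $O(t^{-7/3}\ln t)$.
- **The zone $y\ge2Y$.** Here $z^{\rm app}=\mathcal E_tA$ up to $O(e^{-\kappa y})$. The term $d_3t\Gamma_{yyy}$ cancels the contribution $d_3\Gamma_{yyy}$ in (3.1). What remains is $O(t^{-3}\ln t)\,e^{-\kappa y^2/t}+O(e^{-\kappa y})$, after decreasing $\kappa$.

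It follows that the residual $r$ satisfies $\|r\|_\infty\lesssim t^{-7/3}\ln t$, and

$$\|\xi_{\sqrt t}\,r\|_{3,\sqrt t}\lesssim t^{-25/12}\ln t,\qquad \sup_{1\le\rho\le\sqrt t}\rho^{-1/2}\|\xi_\rho r\|_{-2,\rho}\lesssim t^{-13/6}\ln^2t .\tag{6.2}$$

Finally, $|z^{\rm app}|\lesssim\min(e^{\lambda y},1)$ and

$$\|z^{\rm app}-\mathcal E_t(\alpha\Gamma)\|_{3,\sqrt t}\lesssim t^{-5/4}\ln t .$$

### 6.2 Conclusion

For large $t$, the function $w=z-z^{\rm app}$ satisfies the assumptions of Proposition 4.2, and $\alpha[w]=0$. Hence

$$\|w(t)\|_{3,\sqrt t}\lesssim t^{-3/4-7/10}.$$

With $R^2=t/2$, this gives $K(t/2,R)\lesssim t^{-11/5}$. Proposition 4.1 and (6.2) then yield $\|w(t)\|_{-2,1}\lesssim t^{-21/10}$. By (2.3),

$$|w(t,y)|\lesssim t^{-21/10}(1+y_+)^2 .$$

The function $z^{\rm app}-\Phi$ vanishes for $y\le Y$. By (6.1) it is $O(t^{-21/10}y^3)$ for $y\ge Y$. This proves (1.5). ∎

## 7. The amplitude $\alpha$

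This section proves Theorem 1.3. Each step is an application of Part 3 of Proposition 4.2.

### Continuity

Let $u_0$ and $\tilde u_0$ lie in a bounded subset of $\mathcal X$. Take $w=z-\tilde z$, $t_0=0$ and $A_0=0$. For all large $R$,

$$|\alpha(u_0)-\alpha(\tilde u_0)|\lesssim R^{3/2}\|u_0-\tilde u_0\|_{\mathcal X}+R^{-\infty}.$$

Thus $\alpha$ is continuous, and $\{\alpha\neq0\}$ is open.

### Density

Fix a smooth envelope $A$, supported in $1\le|y|\le2$, with $M(A)\ne0$. Set

$$A_0(y)=R^{-5}A(y/R),\qquad \varphi_R=e^{-\lambda y}\mathcal E_0A_0 .$$

Then $\varphi_R$ has compact support and $\|\varphi_R\|_{\mathcal X}=O(1/R)$. Moreover $M(A_0)=R^{-3}M(A)$ and $N_0=O(R^{-3})$. Therefore

$$\alpha(u_0+\varphi_R)-\alpha(u_0)=R^{-3}\big(M(A)+o(1)\big).$$

If $\alpha(u_0)=0$, then $\alpha(u_0+\varphi_R)\ne0$ for large $R$.

### Small data

Let $R=\lambda^{-1}\ln(1/\delta)$, and translate the datum $\delta\varphi$ by $R$ to the right. By Part 1 of Proposition 4.2, this multiplies $\alpha$ by $e^{(\lambda-ik_*)R}$. The new datum is $z(0,y)=\psi(y-R)$, with $\psi=e^{\lambda y}\varphi$. Estimate (2.5) holds uniformly in $\delta$.

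Set $t_0=\sigma^2=R^{7/4}$ and $z^{\rm lin}=e^{tL}z(0)$. Lemma 2.2, with the weights $e^{\pm(y-R)/\sigma}$, shows that for $t\le t_0$ the weighted norm of $z^{\rm lin}$ on $|y-R|\ge R/2$ is $R^{-\infty}$. On $|y-R|\le R/2$, the potential $V=g(u)/u$ is $R^{-\infty}$. Hence $\|Vz^{\rm lin}\|_{3,R}=R^{-\infty}$. Applying Lemma 2.2 to $z-z^{\rm lin}$ gives

$$\|z(t_0)-z^{\rm lin}(t_0)\|_{3,R}=R^{-\infty}.$$

Expand $\ell$ and the Fourier transform of $\psi$ near $\pm k_*$. Plancherel's formula and the tail bound just obtained give

$$\|z^{\rm lin}(t_0)-\mathcal E_{t_0}A_0\|_{3,R}\lesssim t_0^{-3/4},$$

where

$$A_0=\iota\widehat\varphi\,e^{-ik_*R}\big(G(t_0,y-R)-G(t_0,y+R)\big).$$

We have $|||A_0|||\lesssim t_0^{-1/4}$, so $N_0\lesssim R^{17/16}$ and $R^{-1/10}N_0=o(R)$. On the other hand,

$$M(A_0)=\frac{\iota\widehat\varphi\,e^{-ik_*R}}{2\sqrt\pi D^{3/2}}\,R .$$

Undoing the translation gives the announced equivalent. ∎

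## 8. The pattern behind the front

This section proves Theorem 1.4. Let $v(t,x)=U_1(t,x-c_*t)$ and $T=2\pi/\omega_*$. All derivatives of $v$ are bounded, and they tend to $0$ as $y=x-c_*t\to+\infty$. Since $g$ is odd, uniqueness gives $U_{-1}=-U_1$. By (1.4),

$$v(t+T/2,\ x+c_*T/2)=-v(t,x).\tag{8.1}$$

Introduce the energy density and its flux,

$$\mathcal H=\tfrac12v_{xx}^2+\tfrac\beta2v_x^2-\tfrac\mu2v^2+\tfrac14v^4,\qquad \mathcal J=v_{xx}v_{xt}-v_{xxx}v_t+\beta v_xv_t .$$

They satisfy $\mathcal H_t=\mathcal J_x-v_t^2$. Denote by $\langle\cdot\rangle$ the average over one time period at fixed $y$. Then

$$\frac d{dy}\langle c_*\mathcal H+\mathcal J\rangle=\langle v_t^2\rangle .$$

The quantity $\langle c_*\mathcal H+\mathcal J\rangle$ is bounded and vanishes at $y=+\infty$. So $Q=\int_{\mathbb R}\langle v_t^2\rangle\,dy$ is finite, and this quantity tends to $-Q$ as $y\to-\infty$.

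We have $Q>0$. Otherwise $v$ would be stationary, hence periodic in $x$ by (8.1), hence zero since it decays at $+\infty$.

The finiteness of $Q$ and the derivative bounds imply that $v_t$ and $\mathcal J$ tend to $0$ uniformly as $y\to-\infty$. Any locally uniform limit $u_\infty$ of $v(t_n,\cdot)$ is thus a steady state. It inherits the antiperiodicity from (8.1). Its mean energy is $-Q/c_*<0$, so it is not zero. ∎

## 9. Bibliographical elements, comments, open questions

### The problem and the predictions (Section 1)

For second order scalar equations, the logarithmic delay is due to Bramson [5]. The $t^{-1/2}$ term was proved by Nolen, Roquejoffre and Ryzhik [16]. Roquejoffre's monograph [17] establishes the logarithmic delay and convergence for nonlocal diffusion. The open questions closing its Chapter 4 ask for a rigorous treatment of the fourth order equation, and they are the starting point of this paper. That equation is (1.3) with $\beta=1$. Our results show that its selected front is a travelling wave for $\mu<1/12$ and is time periodic for $\mu>1/12$.

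Marginal stability as a principle of pattern selection goes back to Dee and Langer [8]. The extended Fisher-KPP equation was analysed in this light by Dee and van Saarloos [9]. The expansion of $X(t)$ was derived formally by Ebert and van Saarloos [10]. That of the phase is due, also formally, to Storm, Spruijt, Ebert and van Saarloos [20].

### Earlier rigorous results (Sections 5, 6 and 8)

For the Swift–Hohenberg equation with small $\varepsilon$, modulated fronts were constructed by Collet and Eckmann [6] and by Eckmann and Wayne [12]. Eckmann and Schneider [11] proved a local stability theorem in that regime. Collet and Eckmann [7] showed that steep data cannot spread faster than $c_*$. Scheel [19] constructed modulated fronts for the Cahn–Hilliard equation by topological methods.

The closest selection theorem is that of Avery and Scheel [4]. It treats higher order scalar equations with $k_*=0$, and gives the logarithmic delay for an open set of steep data. It needs no sign condition on $g'$, but it assumes the existence and spectral stability of the critical wave. For the extended Fisher-KPP equation with a small fourth order term, these properties are studied in [18] and [3]. Avery, Carter and de Rijk [2] recently proved the selection of *pushed* pattern-forming fronts in the FitzHugh–Nagumo system. We are not aware of an earlier selection theorem for a pulled pattern-forming front.

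### The method (Sections 2 to 4, and 7)

The use of exponentially weighted estimates in place of the maximum principle is borrowed from [7]. That the front acts as a Dirichlet boundary is the main insight of [10]. It was made rigorous with barriers in [13], [15] and [17]. The iteration in Proposition 4.1 follows the pattern of large-scale Lipschitz estimates in homogenisation [1]. For the classical Fisher-KPP equation, the small data asymptotics of Theorem 1.3 appear in [14].

### Open questions

The data with $\alpha=0$ are not understood. It is natural to expect delays $(3/2+j)\lambda_*^{-1}\ln t$, with $j$ a positive integer. We have not shown that such data always spread at the speed $c_*$. Nor do we know whether $\alpha\ne0$ is dense among data supported in a fixed interval.

Estimate (1.5) describes the solution up to a logarithmic distance behind the front. Further back, the pattern may undergo secondary instabilities, on which our theorems say nothing.

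The curve $\beta=\sqrt{12\mu}$, where $D=0$, requires a different scaling. Nonmonotone functions $g$, such as $g(u)=u^2$ on the whole line, are also outside our scope.
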